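\documentclass[runningheads]{llncs}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage{lmodern}

\begin{document}
\title{Finding cycles of polynomial length in Hamiltonian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study how long a cycle can be found efficiently in an undirected graph that is promised to be Hamiltonian. We give a deterministic polynomial-time algorithm that returns a cycle of length at least $n^c$ in every Hamiltonian graph on $n$ vertices, where $c>0$ is an absolute constant. This improves the bound $n^{\Omega(1/\log\log n)}$ of Feder and Motwani [SODA 2005; Discrete Applied Mathematics, 158(8), pp.~882--893 (2010)]. It also separates the undirected problem from the directed one, for which such an algorithm would imply $\mathsf{P}=\mathsf{NP}$.

The algorithm computes a spanning subgraph of constant maximum degree in which any three vertices lie on a common cycle. Its main ingredient is a rounding lemma that covers all heavy intervals of a linear order by a set of arcs of bounded degree.
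\end{abstract}

\section{Introduction}

Finding a long cycle is among the oldest problems in graph algorithms, and the known upper and lower bounds on its approximability are far apart. Since the work of Karger, Motwani, and Ramkumar~\cite{KMR97}, a central test case has been the one in which the input is promised to be Hamiltonian. The optimum is then known, and the whole difficulty lies in producing a cycle.

For digraphs, this case is well understood. Bj\"orklund, Husfeldt, and Khanna~\cite{BHK04} proved that for every $\varepsilon>0$, a polynomial-time algorithm that finds directed cycles of length $n^{\varepsilon}$ in $n$-vertex Hamiltonian digraphs would imply $\mathsf{P}=\mathsf{NP}$. Their proof rests on the hardness of the directed two disjoint paths problem, which has no undirected counterpart. This leaves the following question.

\medskip
\noindent\textit{Is there a constant $c>0$ such that a cycle of length $n^c$ can be found in polynomial time in every undirected Hamiltonian graph?}
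\medskip

For graphs of bounded degree the answer is positive, with an exponent that depends on the degree~\cite{FMS02,FM10}. Without a degree bound, the best guarantee that we are aware of is $n^{\Omega(1/\log\log n)}$, obtained by Feder and Motwani~\cite{FM10} in 2005. We answer the question affirmatively.

\subsection{Our result}

Graphs are finite, simple and undirected unless stated otherwise.

\begin{theorem}\label{thm:main}
There are a constant $c>0$ and a deterministic polynomial-time algorithm for the following problem.
\begin{description}
\item[Input:] A Hamiltonian graph $G$ on $n$ vertices.
\item[Output:] A cycle of $G$ of length at least $n^c$.
\end{description}
\end{theorem}

A graph is \emph{$3$-cyclable} if any three of its vertices lie on a common cycle. Feder and Motwani showed how to find cycles of polynomial length in $3$-cyclable graphs of bounded degree (Theorem~\ref{thm:fm} below). Our contribution is to construct such a graph inside every Hamiltonian graph.

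\begin{theorem}\label{thm:sparse}
There are a constant $d$ and a deterministic polynomial-time algorithm for the following problem.
\begin{description}
\item[Input:] A Hamiltonian graph $G$.
\item[Output:] A $3$-cyclable spanning subgraph of $G$ of maximum degree at most $d$.
\end{description}
\end{theorem}

If a graph on at least two vertices has a Hamiltonian path, then adding a vertex adjacent to all others makes it Hamiltonian. Applying Theorem~\ref{thm:main} and deleting this vertex again gives the corresponding statement for paths.

\begin{corollary}
In an $n$-vertex graph that has a Hamiltonian path, a path with at least $n^c-1$ vertices can be found in polynomial time.
\end{corollary}

We do not optimize the constants, and the resulting $c$ is very small. Our proof uses that the hidden cycle is spanning. It does not yield cycles of length $L^{\Omega(1)}$ in arbitrary graphs of circumference $L$.

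\subsection{Two versus a constant}

Our approach resembles the argument by which Cardinal and Steiner~\cite{CS23} proved that shortest paths on perfect matching polytopes are hard to approximate. They associate with a Hamiltonian digraph a minimization problem with two properties. First, the hidden Hamiltonian cycle provides a solution of value two. Second, every solution of value $k$ can be converted into a directed cycle of length $n^{\varepsilon(k)}$, where $\varepsilon(k)>0$ depends only on $k$. In their case the value is a number of cycle flips. As long directed cycles are hard to find, so are solutions of constant value.

Our argument runs in the algorithmic direction: for undirected graphs, we need a problem with the same two properties in which a constant value \emph{can} be reached. Their lemmas on flips play no role in our proofs. The value will instead be the maximum degree of a $3$-cyclable spanning subgraph. A Hamiltonian cycle has value two, and the conversion into a long cycle is the earlier theorem of Feder and Motwani, to whom, with Subi~\cite{FMS02}, the use of $3$-cyclability for this purpose is due. Their bound $n^{\Omega(1/\log\log n)}$ corresponds to a polylogarithmic value.

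To reach a constant value, we start from a spanning tree of maximum degree three and add edges in a constant number of rounds. The hidden cycle shows that a linear program for destroying all obstructions to $3$-cyclability is feasible. Each round arranges some of the relevant cuts as intervals of a linear order, and applies the same rounding lemma to them.

\subsection{Related works}

\subsubsection*{Long paths and cycles.}

Color-coding~\cite{AYZ95} finds paths and cycles of logarithmic length whenever they exist. Superlogarithmic guarantees were obtained by Vishwanathan~\cite{V04} for Hamiltonian graphs and by Bj\"orklund and Husfeldt~\cite{BH03} in general. Gabow~\cite{G07} went beyond polylogarithmic length, and Gabow and Nie~\cite{GN08} reached $\exp(\Omega(\sqrt{\log L}))$ in graphs of circumference $L$. Jackson and Wormald~\cite{JW93} proved that $3$-connected graphs of bounded degree have cycles of polynomial length; algorithmic versions appear in~\cite{FMS02,CGYZ06,FM10}. On the negative side, there is no constant-factor approximation unless $\mathsf{P}=\mathsf{NP}$~\cite{KMR97}, even in cubic Hamiltonian graphs~\cite{BST99}.

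\subsubsection*{Network design with degree bounds.}

F\"urer and Raghavachari~\cite{FR94} compute a spanning tree whose maximum degree is within one of the optimum. Jain's iterative rounding~\cite{J01} was extended to degree constraints in~\cite{LNSS09,SL15}, and to degree-bounded vertex connectivity by Fukunaga, Nutov, and Ravi~\cite{FNR15}. Our rounding procedure follows this method. Our first round (Lemma~\ref{lem:one}) is a known type of statement~\cite{FNR15}, and we include a short proof for completeness.

These works bound the number of tight constraints by uncrossing them. The cuts that we have to cover are those of large fractional weight, and this family is not closed under uncrossing; a similar difficulty arises for the problem of covering small cuts~\cite{BCGI23}. We replace uncrossing by a sweep along the linear order. Sweeps of this kind are familiar from colorings with respect to bottomless rectangles~\cite{A13}.

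\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:sparse}}

\subsection{Preliminaries}

Throughout, $G=(V,E)$ is a Hamiltonian graph on $n\ge3$ vertices, and all subgraphs denoted by $H$ are spanning. For $A\subseteq V$, we write $N_H(A)$ for the set of vertices outside $A$ that have an $H$-neighbor in $A$. A \emph{weighting} is a vector $x\in\mathbb{Q}_{\ge0}^E$ in which the edges at each vertex have total weight at most $2$. For disjoint $A,B\subseteq V$, we let $x(A,B)$ be the total weight of the edges of $G$ between $A$ and $B$.

We rely on two results about $3$-cyclable graphs. The first is a special case of a statement in~\cite{FM10}, where it suffices that the graph has a $3$-cyclable minor of the given order.

\begin{theorem}[Feder, Motwani~\cite{FM10}]\label{thm:fm}
In a $3$-cyclable graph with $n$ vertices and maximum degree $d$, a cycle of length $n^{\Omega(1/\log d)}$ can be found in polynomial time.
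\end{theorem}

The second is usually stated with three cases. We merge the first two.

\begin{theorem}[Watkins, Mesner~\cite{WM67}]\label{thm:wm}
Let $H$ be a $2$-connected graph that is not $3$-cyclable. Then there are pairwise disjoint nonempty vertex sets $A_1,A_2,A_3$, and two-element vertex sets $S_1,S_2,S_3$ disjoint from $A_1\cup A_2\cup A_3$, such that $N_H(A_i)\subseteq S_i$ for all $i$ and one of the following holds.
\begin{enumerate}
\item The sets $S_1,S_2,S_3$ have a common vertex.
\item The graph $H-(A_1\cup A_2\cup A_3)$ has exactly two components, each containing one vertex of every $S_i$.
\end{enumerate}
\end{theorem}

It is convenient to describe these configurations without reference to a graph.

\begin{definition}
A \emph{pattern} is a partition of $V$ into nonempty sets $A_1,A_2,A_3,U,W$, together with \emph{poles} $y_1,y_2,y_3\in U$ and $z_1,z_2,z_3\in W$, not necessarily distinct. It is \emph{degenerate} if $|U|=1$. An edge \emph{violates} the pattern if
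\begin{enumerate}
\item it joins $A_i$ to $V\setminus(A_i\cup\{y_i,z_i\})$ for some $i$, or
\item it joins $U$ to $W$ and the pattern is not degenerate.
\end{enumerate}
An \emph{obstruction} of $H$ is a pattern that no edge of $H$ violates.
\end{definition}

If $H\subseteq H'$, then every obstruction of $H'$ is an obstruction of $H$.

\begin{lemma}\label{lem:patterns}
\begin{enumerate}
\item A $2$-connected graph without obstructions is $3$-cyclable.
\item A Hamiltonian cycle has no obstruction.
\item For fixed $\Delta$, the obstructions of a connected graph of maximum degree at most $\Delta$ can be listed in polynomial time.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item follows from Theorem~\ref{thm:wm}. In its first case, let $U$ consist of a common vertex of the $S_i$ and let $W$ contain all remaining vertices. In its second case, let $U$ and $W$ be the two components.

Suppose that a Hamiltonian cycle $C$ has an obstruction. Every component of $C[A_i]$ is a path that continues at both ends to $y_i$ or $z_i$. Since $C$ is not contained in $A_i\cup\{y_i,z_i\}$, there is exactly one such path, and it leads from $y_i$ to $z_i$. Hence exactly three edges of $C$ join $U$ to $A_1\cup A_2\cup A_3$. This is impossible if $|U|=1$. Otherwise these are all the edges of $C$ leaving $U$, whose number must be even.

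For the last item, there are at most $n^6$ choices of poles. Deleting them leaves at most $6\Delta$ components, each of which lies within one of the five parts.
\qed\end{proof}

Our main tool is the following lemma, which is proved in Section~\ref{sec:intervals}. An arc \emph{leaves} a set if its tail is in the set and its head is not. We write $\kappa(b):=72b+10$.

\begin{lemma}\label{lem:intervals}
Consider a directed multigraph on a linearly ordered finite set, with nonnegative rational arc weights, in which the arcs with any given head have total weight at most $b$. One can compute in polynomial time a set $F$ of arcs such that
\begin{enumerate}
\item every element is an end of at most $\kappa(b)$ arcs of $F$, and
\item every interval whose leaving arcs have total weight at least $1$ is left by an arc of $F$.
\end{enumerate}
\end{lemma}

\subsection{Construction}

The subgraph is built in three stages, each based on Lemma~\ref{lem:intervals}. The first stage removes cut vertices.

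\begin{lemma}\label{lem:one}
A $2$-connected spanning subgraph of $G$ of maximum degree at most $3+3\kappa(4)$ can be computed in polynomial time.
\end{lemma}

Cuts with two vertices cannot all be removed, since $G$ may have such cuts. The second stage makes sure that the remaining ones are almost respected by a given weighting $x$. For distinct $a,b\in V$, the \emph{leak} $\lambda_H(a,b)$ is the total $x$-weight of the edges of $G$ that join two different components of $H-\{a,b\}$. Adding edges to $H$ never increases a leak.

\begin{lemma}\label{lem:two}
For all fixed $\Delta$ and rational $\varepsilon>0$ there is a constant $\Delta'$ with the following property. Given a weighting $x$ and a $2$-connected $H\subseteq G$ of maximum degree at most $\Delta$, one can compute in polynomial time a graph $H'$ with $H\subseteq H'\subseteq G$ and maximum degree at most $\Delta'$, all of whose leaks are less than $\varepsilon$.
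\end{lemma}

The third stage removes the remaining obstructions. Put
\[
\kappa_0:=\kappa(6),\qquad \varepsilon_0:=\frac{1}{6\kappa_0+8}.
\]

\begin{lemma}\label{lem:three}
Let $x$ be a weighting and let $H\subseteq G$ be $2$-connected, of maximum degree at most $\Delta$. Suppose that all leaks of $H$ are less than $\varepsilon_0$, and that for every obstruction of $H$, the edges of $G$ violating it have total weight at least $1$. Then one can compute in polynomial time a graph $H'$ with $H\subseteq H'\subseteq G$ that has no obstruction and has maximum degree at most $\Delta+(\Delta^3+3)\kappa_0$.
\end{lemma}

Given these lemmas, both theorems follow quickly.

\begin{proof}[Theorems~\ref{thm:main} and~\ref{thm:sparse}]
Let $H_1$ be the graph from Lemma~\ref{lem:one}, and consider the system
\begin{align}
\sum_{e\ni v}x_e&\le 2 &&(v\in V),\\
\sum_{e\text{ violates }O}x_e&\ge1 &&(O\text{ an obstruction of }H_1),\label{eq:violate}\\
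x_e&\ge0 &&(e\in E).
\end{align}
By Lemma~\ref{lem:patterns}, it can be written down in polynomial time, and the incidence vector of a Hamiltonian cycle satisfies it. We compute a solution $x$ by linear programming.

Lemma~\ref{lem:two}, applied to $H_1$, $x$ and $\varepsilon_0$, gives a graph $H_2\supseteq H_1$. Every obstruction of $H_2$ is an obstruction of $H_1$, so by~\eqref{eq:violate} we may apply Lemma~\ref{lem:three} to $H_2$ and $x$. The resulting graph $H_3$ is $2$-connected and has no obstruction, hence it is $3$-cyclable. Its maximum degree is bounded by an absolute constant. This proves Theorem~\ref{thm:sparse}, and Theorem~\ref{thm:main} follows by applying Theorem~\ref{thm:fm} to $H_3$.
\qed\end{proof}

\subsection{Proof of Lemma~\ref{lem:one}}

\begin{proof}[Lemma~\ref{lem:one}]
As $G$ has a spanning tree of maximum degree two, the algorithm of~\cite{FR94} finds a spanning tree $T$ of maximum degree at most three. Root $T$ at a leaf, so that every vertex has at most two children, and order $V$ in preorder.

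A \emph{branch} at a non-root vertex $p$ is a nonempty union of the subtrees rooted at children of $p$. There are at most three branches at $p$, and each is an interval. By linear programming, we compute a weighting $x$ with
\[
x\bigl(A,V\setminus(A\cup\{p\})\bigr)\ge1
\]
for every non-root vertex $p$ and every branch $A$ at $p$. Such a weighting exists because a Hamiltonian cycle stays connected when $p$ is deleted.

For every ordered pair $(v,u)$ with $vu\in E$, create an arc of weight $x_{vu}$ from $v$ to a vertex $u'$ defined as follows. If $u$ is a proper ancestor of $v$, then $u'$ is the child of $u$ on the path to $v$. Otherwise $u'=u$. The arcs with any given head weigh at most $4$.

Let $A$ be a branch at $p$ and let $v\in A$. We claim that $u'\in A$ if and only if $u\in A\cup\{p\}$. If $u$ is not a proper ancestor of $v$, this holds because $u'=u\ne p$. If it is, then both conditions say that $u$ lies on the path from $p$ to $v$.

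Apply Lemma~\ref{lem:intervals}, and add to $T$ the edges of $G$ from which the chosen arcs were created. In the resulting graph $H$, every branch $A$ at every non-root vertex $p$ has an edge to $V\setminus(A\cup\{p\})$. A component of $H-p$ missing the root would be a branch without such an edge, so $H-p$ is connected. Deleting the root does not even disconnect $T$. Thus $H$ is $2$-connected.

An added edge at a vertex $u$ comes from an arc with an end at $u$ or at a child of $u$. Hence the maximum degree is at most $3+3\kappa(4)$.
\qed\end{proof}

\subsection{Proof of Lemma~\ref{lem:two}}

\begin{proof}[Lemma~\ref{lem:two}]
Fix an edge $st$ of $H$ and put $\eta:=\varepsilon/\Delta$. We perform $\Delta$ rounds. To describe one round, let $H$ now denote the current graph and let $\delta$ be its maximum degree. A \emph{side} is a set $A\subseteq V\setminus\{s,t\}$ such that $H[A]$ is connected and $|N_H(A)|=2$. Since $H$ is $2$-connected, the sides are exactly the components of the graphs $H-\{a,b\}$ that avoid $s$ and $t$. In particular, they can be listed in polynomial time.

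\medskip
\noindent\textbf{Claim (A).} One can compute in polynomial time a linear order of $V$ in which every side $A$ is an interval, one vertex of $N_H(A)$ precedes $A$ and is adjacent to its first vertex, and the other follows $A$ and is adjacent to its last vertex.

\begin{proof}[Claim (A)]
Compute an $st$-numbering of $H$~\cite{ET76}. This is an order with $s$ first and $t$ last, in which every other vertex has an earlier and a later neighbor. The first vertex of a side $A$ has a neighbor $a$ that precedes $A$, and the last vertex has a neighbor $b$ that follows $A$. So $N_H(A)=\{a,b\}$. We call $a$ the \emph{entry} and $b$ the \emph{exit} of $A$.

Orient all edges forward. Every topological order of this acyclic digraph is again an $st$-numbering, so it suffices to find one in which all sides are intervals.

Two intersecting sides $A,A'$ with the same entry are nested. Indeed, suppose that their exits satisfy $b\le b'$. Then $b'\notin A$, so the connected set $A$ avoids $N_H(A')$ and meets $A'$, which gives $A\subseteq A'$. We can therefore list the out-neighbors of each vertex $a$ so that, for every side $A$ with entry $a$, those lying in $A$ are consecutive.

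Run a depth-first search from $s$ using these lists, and order the vertices by decreasing finishing time. This is a topological order. Let $A$ be a side with entry $a$ and exit $b$, and consider the period in which the search processes the arcs from $a$ into $A$. These are the only arcs entering $A$, and every vertex of $A$ can be reached from $a$ within $A\cup\{a\}$. So all of $A$ is discovered and finished in this period. Any other vertex finished in this period is reachable from $b$. As $b$ is reachable from every vertex of $A$, such a vertex finishes before all of $A$. Hence the vertices of $A$ finish consecutively.
\qed\end{proof}

Fix this order. For every ordered pair $(v,u)$ with $vu\in E$, create an arc of weight $x_{vu}/\eta$ from $v$ to $u'$. Here $u'$ is the vertex of $\{u\}\cup N_H(\{u\})$ that is closest to $v$ in the order, among those lying between $u$ and $v$ (both included).

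Let $A$ be a side containing $v$. Then
\begin{equation}\label{eq:side}
u'\in A\quad\Longleftrightarrow\quad u\in A\cup N_H(A).
\end{equation}
The implication from left to right holds because $u'$ is equal or adjacent to $u$. For the converse, assume by symmetry that $u<v$. If $u\in A$, then $u'\in[u,v]\subseteq A$. If $u\in N_H(A)$, then $u$ is adjacent to the first vertex of $A$, so $u'$ lies between that vertex and $v$.

The arcs with any given head weigh at most $2(\delta+1)/\eta$. Apply Lemma~\ref{lem:intervals} and add the corresponding edges of $G$ to $H$. This raises the maximum degree by at most $(\delta+1)\,\kappa(2(\delta+1)/\eta)$. By~\eqref{eq:side}, every side $A$ with
\begin{equation}\label{eq:heavyside}
x\bigl(A,V\setminus(A\cup N_H(A))\bigr)\ge\eta
\end{equation}
receives an edge to $V\setminus(A\cup N_H(A))$. This completes the round. After $\Delta$ rounds, the maximum degree is bounded in terms of $\Delta$ and $\varepsilon$.

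Now fix distinct vertices $a,b$. Initially $H-\{a,b\}$ has at most $\Delta$ components, as each contains a neighbor of $a$, and this number never grows. At most one component meets $\{s,t\}$, and all others are sides. So if $\lambda_H(a,b)\ge\varepsilon$ at the start of a round, one of these sides satisfies~\eqref{eq:heavyside}, and the number of components drops during the round. This can happen at most $\Delta-1$ times. Since leaks never increase, the final leak is less than $\varepsilon$.
\qed\end{proof}

\subsection{Proof of Lemma~\ref{lem:three}}

We use Tutte's decomposition~\cite{T66}, which can be computed in polynomial time~\cite{HT73}, in the following form. Every $2$-connected graph $H$ has a tree-decomposition in which adjacent bags share exactly two vertices and every torso is a cycle or is $3$-connected. The \emph{torso} $J_X$ of a bag $X$ arises from $H[X]$ by making adjacent every pair of vertices that $X$ shares with an adjacent bag.

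We call $X$ \emph{rigid} if $J_X$ is $3$-connected, and we call the components of $H-X$ the \emph{pockets} of $X$. By $2$-connectivity, every pocket $Q$ has exactly two neighbors, and the edges of $J_X$ are precisely the edges of $H[X]$ and the pairs $N_H(Q)$. For $S\subseteq X$, let $\widehat S$ be the union of $S$ and all pockets $Q$ with $N_H(Q)\subseteq S$.

\begin{proof}[Lemma~\ref{lem:three}]
Consider an obstruction of $H$. The edges from $A_i$ to $V\setminus(A_i\cup\{y_i,z_i\})$ are counted in $\lambda_H(y_i,z_i)$, so they weigh less than $\varepsilon_0$. As the violating edges weigh at least $1$ in total, we conclude that
\begin{equation}\label{eq:uw}
\text{every obstruction of $H$ is non-degenerate and satisfies } x(U,W)\ge1-3\varepsilon_0.
\end{equation}
In particular, $H$ has no edge between $U$ and $W$, so the roles of $U$ and $W$ may be exchanged.

A \emph{heavy cut} of a rigid bag $X$ is a partition $X=S\cup S'$ such that exactly three edges of $J_X$ join $S$ to $S'$ and $x(\widehat S,\widehat{S'})\ge1-3\varepsilon_0$. The heavy cuts can be listed in polynomial time by trying all triples of edges.

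\medskip
\noindent\textbf{Claim (B).} For every obstruction of $H$, some rigid bag has a heavy cut $S\cup S'$ with $\widehat S\subseteq U$ and $\widehat{S'}\subseteq W$.

\begin{proof}[Claim (B)]
We may assume that the obstruction is minimal, in the sense that no obstruction has parts $U'\subseteq U$ and $W'\subseteq W$ with one of the inclusions strict.

The poles $y_1,y_2,y_3$ are distinct. If, say, $y_1=y_2$, then moving $U\setminus\{y_1\}$ into $A_3$ and replacing $y_3$ by $y_1$ gives a degenerate obstruction, contrary to~\eqref{eq:uw}.

Next, $H[U]$ is $2$-connected. Otherwise, as $|U|\ge3$, there is $p\in U$ such that $H[U]-p$ is disconnected. One of its components $Y$ contains at most one pole, say neither $y_2$ nor $y_3$. Then $y_1\in Y$, or else $p$ would be a cut vertex of $H$. Moving $Y$ into $A_1$ and replacing $y_1$ by $p$ contradicts minimality. In the same way, $z_1,z_2,z_3$ are distinct and $H[W]$ is $2$-connected.

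By $2$-connectivity of $H$, there is a path $P_i$ from $y_i$ to $z_i$ with interior in $A_i$. The three paths are disjoint. For every set $Z$ of two vertices, the poles outside $Z$ lie in one component of $H-Z$. Indeed, if $Z\subseteq U$, then each remaining $y_i$ is joined by $P_i$ to the connected set $W$, and the case $Z\subseteq W$ is symmetric. In all other cases, $U\setminus Z$ and $W\setminus Z$ are connected and some $P_i$ avoids $Z$.

Thus every edge of the decomposition tree has all six poles in the bags on one of its sides. Direct it towards that side. The bag $X$ at a sink contains all six poles. It is rigid, because on a cycle $J_X$ two of the poles would separate two others, and they would then do so in $H$ as well.

Since $J_X-\{y_i,z_i\}$ is connected, the set $X\setminus\{y_i,z_i\}$ lies in one component of $H-\{y_i,z_i\}$. This component contains the other four poles, so $X\cap A_i=\emptyset$. Hence $S:=X\cap U$ and $S':=X\cap W$ partition $X$.

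A pocket of $X$ is connected and contains no pole, so it lies within one of the five parts. If it lies in $U$ or in $W$, then so do its two neighbors. If it lies in $A_i$, its neighbors are $y_i$ and $z_i$. Therefore $\widehat S=U$ and $\widehat{S'}=W$, and the edges of $J_X$ between $S$ and $S'$ are $y_1z_1$, $y_2z_2$ and $y_3z_3$. The cut is heavy by~\eqref{eq:uw}.
\qed\end{proof}

We will add to $H$ an edge between $\widehat S$ and $\widehat{S'}$ for every heavy cut of every rigid bag. By Claim~(B) and~\eqref{eq:uw}, the resulting graph $H'$ then has no obstruction.

Root the decomposition tree and process the rigid bags in order of non-decreasing depth. When a bag $X$ is processed, call a pocket $Q$ of $X$ \emph{upper} if $N_H(Q)$ is the pair that $X$ shares with its parent. Call it \emph{blocked} if it contains an end of an edge chosen for an earlier bag. The \emph{elements} of $X$ are its vertices, viewed as singletons, and its pockets. They partition $V$. All elements except the upper and blocked pockets are \emph{available}.

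The edges chosen for $X$ will satisfy the following conditions.
\begin{enumerate}
\item[(i)] Each of them joins two different available elements.
\item[(ii)] Every vertex of $X$ meets at most $\kappa_0$ of them, and every pocket of $X$ meets at most $3\kappa_0$.
\item[(iii)] For every heavy cut $S\cup S'$ of $X$, one of them joins $\widehat S$ to $\widehat{S'}$.
\end{enumerate}
Suppose that this has been achieved for all rigid bags before $X$.

\medskip
\noindent\textbf{Claim (C).} At most $3\kappa_0$ pockets of $X$ are blocked and not upper.

\begin{proof}[Claim (C)]
If $X$ is the root, nothing is blocked. Otherwise let $\{a,b\}$ be the pair shared with the parent, and let $M$ be the union of $X\setminus\{a,b\}$ and all pockets that are not upper. Then $H[M]$ is connected, because $J_X-\{a,b\}$ is connected and each of these pockets has a neighbor in $X\setminus\{a,b\}$.

An earlier bag $X'$ is not a descendant of $X$, so its vertices lie in $\{a,b\}$ or in upper pockets of $X$. Hence $M$ is disjoint from $X'$ and lies in a single pocket of $X'$. The first earlier bag that chooses an edge meeting $M$ places at most $3\kappa_0$ ends in $M$, by (i) and (ii). For every subsequent bag before $X$, the pocket containing $M$ is blocked, so no further ends are placed in $M$.
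\qed\end{proof}

We now set up an instance of Lemma~\ref{lem:intervals}. Fix a vertex of $X$, and let $\mathcal{S}$ contain, for each heavy cut of $X$, the part that avoids this vertex. Any two sets in $\mathcal S$ are nested or disjoint. To see this, write $\partial(Y)$ for the number of edges of $J_X$ leaving $Y$, and suppose that $S_1,S_2\in\mathcal S$ are neither. We have
\[
\partial(S_1\cap S_2)+\partial(S_1\cup S_2)\le6,\qquad
\partial(S_1\setminus S_2)+\partial(S_2\setminus S_1)\le6.
\]
As $J_X$ is $3$-edge-connected, all four terms equal $3$. But $\partial(S_1)=3$ has the same parity as $\partial(S_1\cap S_2)+\partial(S_1\setminus S_2)=6$, a contradiction.

For an element $f$, let $\pi(f):=f$ if $f$ is a vertex of $X$, and $\pi(f):=N_H(f)$ if $f$ is a pocket. For $S\in\mathcal S$, let $S^*$ be the set of elements $f$ with $\pi(f)\subseteq S$. The union of these elements is $\widehat S$. The sets $S^*$ are again pairwise nested or disjoint, so we can order the elements in such a way that every $S^*$ is an interval.

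Consider an ordered pair $(v,u)$ with $vu\in E$, such that $v\in f$ and $u\in g$ for available elements $f,g$ with $\pi(f)\cap\pi(g)=\emptyset$. We create an arc of weight $2x_{vu}$ from $f$ to a vertex $p\in\pi(g)$, chosen as follows. The sets $S\in\mathcal S$ with $f\in S^*$ form a chain. If one of them meets $\pi(g)$, we take $p$ in the smallest such set, and otherwise we take $p$ arbitrarily. For every $S\in\mathcal S$, with $S':=X\setminus S$, this choice ensures that
\begin{equation}\label{eq:leave}
\text{the arc leaves }S^*
\iff \pi(f)\subseteq S\text{ and }\pi(g)\subseteq S'
\iff v\in\widehat S\text{ and }u\in\widehat{S'}.
\end{equation}

If an edge joins a pocket $Q$ to an element $f$ with $\pi(f)\cap\pi(Q)=\emptyset$, then it is counted in the leak of the pair $N_H(Q)$. We use this observation twice.

First, a vertex $p\in X$ is adjacent to at most two pockets, since three of them would form a degenerate obstruction with $U=\{p\}$. So the arcs with head $p$ weigh at most $2(2+2\varepsilon_0)\le6$.

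Second, among the edges between $\widehat S$ and $\widehat{S'}$, those meeting an upper pocket weigh at most $\varepsilon_0$ in total. By Claim~(C), those meeting another unavailable pocket weigh at most $3\kappa_0\varepsilon_0$. By~\eqref{eq:leave}, the arcs leaving $S^*$ therefore weigh at least
\[
2\bigl(1-3\varepsilon_0-\varepsilon_0-3\kappa_0\varepsilon_0\bigr)=1.
\]

Apply Lemma~\ref{lem:intervals} with $b=6$, and choose for $X$ the edges from which the returned arcs were created. Condition (i) holds by construction, and (iii) follows from~\eqref{eq:leave}. A chosen edge meeting an element $f$ comes from an arc with an end at $f$ or in $\pi(f)$, which gives (ii).

It remains to bound the degrees. Let $v\in V$. Once a chosen edge meets $v$, every later pocket containing $v$ is blocked. So the bags that do not contain $v$ contribute at most $3\kappa_0$ edges at $v$ altogether. Each rigid bag containing $v$ contributes at most $\kappa_0$, and we finish by showing that there are at most $\Delta^3$ such bags.

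For a bag $X\ni v$, every edge $vw$ of $H$ \emph{represents} an edge of $J_X$ at $v$: the edge $vw$ if $w\in X$, and the pair $N_H(Q)$ if $w$ lies in the pocket $Q$. Every edge of $J_X$ at $v$ is represented. If $X$ is rigid, we can thus assign to it three edges of $H$ at $v$ that represent distinct edges of $J_X$.

Let $X,X'$ be distinct rigid bags containing $v$. An edge of the decomposition tree between them yields a partition $V=Y\cup Y'\cup\{v,w\}$ with no edge of $H$ between $Y$ and $Y'$, where $X\cap Y'=X'\cap Y=\emptyset$. Every component of $H[Y']$ is adjacent to $w$. Hence all edges from $v$ to $Y'\cup\{w\}$ represent the same edge of $J_X$: this edge is $vw$ if $w\in X$, and otherwise $Y'\cup\{w\}$ lies in one pocket of $X$. Likewise, all edges from $v$ to $Y\cup\{w\}$ represent the same edge of $J_{X'}$. Of any three edges at $v$, two belong to one of these two groups. So $X$ and $X'$ are assigned different triples, and the bound follows.
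\qed\end{proof}

\subsection{Proof of Lemma~\ref{lem:intervals}}\label{sec:intervals}

\begin{proof}[Lemma~\ref{lem:intervals}]
Identify the ordered set with $\{1,\dots,N\}$ and discard loops. If the arcs leaving an interval weigh at least $1$, then those pointing left or those pointing right weigh at least $1/2$. We treat the two directions separately and multiply all weights by $6$.

It thus suffices to solve the following problem. All arcs point left, and the arcs with any given head weigh at most $6b$. We seek a set $F$ with out-degrees at most $1$ and in-degrees at most $36b+4$ that leaves every interval whose leaving arcs weigh at least $3$.

\medskip
\noindent\emph{The sweep.}
The \emph{$i$-weight} of a set $B\subseteq[i,N]$ is the total weight of the arcs with tail in $B$ and head smaller than $i$. It does not increase when $i$ decreases. For $i=N,N-1,\dots,1$ we define a partition $\mathcal P_i$ of $[i,N]$ into intervals, called \emph{blocks}. Starting from $\mathcal P_{i+1}$, where $\mathcal P_{N+1}=\emptyset$, add the block $\{i\}$. Then, as long as two consecutive blocks both have $i$-weight less than $1$, merge them. By induction, every block of $\mathcal P_i$ with more than one element has $i$-weight less than $2$.

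If $\mathcal P_i$ has a block of $i$-weight at least $1$, let $B_i$ be the leftmost one, and let $R_i$ be the set of arcs with tail in $B_i$ and head smaller than $i$. Note that $B_i$ is the first or the second block of $\mathcal P_i$.

Suppose that the arcs leaving $[i,j]$ weigh at least $3$. Then $B_i$ exists, since otherwise $\mathcal P_i$ is a single block of $i$-weight less than $1$. Moreover $B_i\subseteq[i,j]$. For if $j<\max B_i$, then $[i,j]\cap B_i$ is a proper subset of $B_i$ of $i$-weight more than $2$, whereas a block of that weight is a singleton.

So it is enough that $F$ meets every $R_i$. Among arcs with the same tail we need only keep one with the smallest head, and therefore we can ignore the bound on out-degrees.

\medskip
\noindent\emph{Rounding.}
We maintain the set $F$, a set $L$ of undecided arcs, the set $I$ of indices $i$ for which $R_i$ is defined and disjoint from $F$, and a set $D$ of elements $u$ with capacities $b_u$. Initially $F$ is empty, all arcs are undecided, $D=[1,N]$, and $b_u=6b$ for all $u$. Consider the polyhedron of all $z\in\mathbb{R}^L_{\ge0}$ with
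\[
\sum_{e\in R_i\cap L}z_e\ge1\quad(i\in I),\qquad
\sum_{e\in L\text{ with head }u}z_e\le b_u\quad(u\in D).
\]
Initially it contains the vector of arc weights. While $I\ne\emptyset$, we compute a vertex $z$ and perform one of the following steps.
\begin{enumerate}
\item If $z_e=0$ for some $e\in L$, delete $e$ from $L$.
\item If $z_e\ge1/6$ for some $e\in L$, move $e$ from $L$ to $F$, update $I$, and lower the capacity of the head of $e$ by $z_e$.
\item If some $u\in D$ is the head of at most four arcs of $L$, delete $u$ from $D$.
\end{enumerate}
After each step, the restriction of $z$ is feasible and $|L|+|D|$ has decreased. An element becomes the head of at most $36b$ arcs of $F$ while it belongs to $D$, and of at most four afterwards. It remains to prove that some step always applies.

\medskip
\noindent\emph{Counting tight constraints.}
Suppose that $I\ne\emptyset$ and no step applies. Then $L\neq\emptyset$ and $0<z_e<1/6$ for all $e\in L$. From now on, write $R_i$ for $R_i\cap L$. The vertex $z$ is determined by $|L|$ linearly independent tight constraints, none of which is a nonnegativity constraint. So there is a set $T\subseteq I$ with $|L|\le|T|+|D|$ such that the sets $R_i$, $i\in T$, are distinct and have $z$-weight exactly $1$. Each of them has at least seven arcs.

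For $i<k$ in $T$, either $B_k\subseteq B_i$ or $B_k\cap B_i=\emptyset$. In the first case we say that $k$ is \emph{below} $i$. Indices with intersecting blocks are comparable. Hence $T$ is a rooted forest, and for each arc $e$ the indices $i\in T$ with $e\in R_i$ form a chain. Let $\ell$ be the number of leaves, and $q$ the number of \emph{unary} nodes, those with exactly one child. Then $|T|\le q+2\ell$, so
\begin{equation}\label{eq:upper}
|L|\le q+2\ell+|D|.
\end{equation}

Let $i$ be a unary node with child $k$. The sets $R_i$ and $R_k$ are distinct and have the same $z$-weight, so we can pick arcs
\[
e_i\in R_i\setminus R_k,\qquad f_i\in R_k\setminus R_i.
\]
The head of $e_i$ is smaller than $i<k$, so its tail is not in $B_k$. Thus $i$ is the lowest node whose set contains $e_i$. A leaf is the lowest node for each of its arcs. Therefore
\begin{equation}\label{eq:births}
|L|\ge q+7\ell.
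\end{equation}
The tail of $f_i$ lies in $B_k\subseteq B_i$, so its head lies in $[i,k-1]$. Thus $k$ is the highest node whose set contains $f_i$, and the arcs $f_i$ are distinct. The next claim shows that their heads are spread out.

\medskip
\noindent\textbf{Claim (D).} After discarding at most $\ell$ unary nodes, every element is the head of at most two of the remaining arcs $f_i$.

\begin{proof}[Claim (D)]
Call a block of $\mathcal P_r$ \emph{marked} if it contains $B_k$ for some $k\in T$ with $k\ge r$. A unary node $i$ with child $k$ is \emph{open} at time $r$ if $i<r\le k$. Its \emph{block} at that time is the block of $\mathcal P_r$ containing $B_k$, which is marked. Its \emph{rank} is the number of marked blocks of $\mathcal P_r$ to the left of its block.

Distinct nodes that are open at time $r$ have distinct blocks, and hence distinct ranks. Indeed, suppose that $i,i'$, with children $k,k'$, have the same block. As $i<r$, this block is contained in $B_i$, so $k'$ is below $i$. Since $i$ is unary, $k'$ equals $k$ or is below $k$. By symmetry $k=k'$, and so $i=i'$.

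Discard the unary nodes that have rank at least $2$ at some time when they are open. Let $i$ be such a node, with child $k$, and let $r$ be the largest such time. The rank at time $k$ is at most $1$, because $B_k$ is the first or second block of $\mathcal P_k$. So $r<k$, and the rank increases from time $r+1$ to time $r$.

Every marked block of $\mathcal P_r$ contains a marked block of $\mathcal P_{r+1}$, with the single exception of $B_r$ when $r$ is a leaf of $T$. It follows that $r$ is a leaf and that $i$ has rank exactly $2$ at time $r$. At most one node has rank $2$ at time $r$. Hence at most $\ell$ nodes are discarded.

If $u$ is the head of $f_i$, then $i$ is open at time $u+1$. The remaining nodes open at that time have distinct ranks in $\{0,1\}$, so there are at most two of them.
\qed\end{proof}

Since the third step does not apply, every $u\in D$ is the head of at least five arcs of $L$. At least three of these differ from the remaining arcs $f_i$. Therefore
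\begin{equation}\label{eq:deaths}
|L|\ge q-\ell+3|D|.
\end{equation}
Adding~\eqref{eq:births} and~\eqref{eq:deaths} and comparing with~\eqref{eq:upper}, we obtain
\[
2q+6\ell+3|D|\le2|L|\le2q+4\ell+2|D|.
\]
This forces $\ell=|D|=0$. But then $T$ is empty, and so is $L$, a contradiction.
\qed\end{proof}

\begin{thebibliography}{99}

\bibitem{AYZ95}
N.~Alon, R.~Yuster, and U.~Zwick.
Color-coding.
\emph{J. ACM}, 42(4):844--856, 1995.

\bibitem{A13}
A.~Asinowski et al.
Coloring hypergraphs induced by dynamic point sets and bottomless rectangles.
In \emph{Proc. WADS}, 2013.

\bibitem{BCGI23}
I.~Bansal, J.~Cheriyan, L.~Grout, and S.~Ibrahimpur.
Improved approximation algorithms by generalizing the primal-dual method beyond uncrossable functions.
In \emph{Proc. ICALP}, 2023.

\bibitem{BST99}
C.~Bazgan, M.~Santha, and Z.~Tuza.
On the approximation of finding a(nother) Hamiltonian cycle in cubic Hamiltonian graphs.
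\emph{J. Algorithms}, 31(1):249--268, 1999.

\bibitem{BH03}
A.~Bj\"orklund and T.~Husfeldt.
Finding a path of superlogarithmic length.
\emph{SIAM J. Comput.}, 32(6):1395--1402, 2003.

\bibitem{BHK04}
A.~Bj\"orklund, T.~Husfeldt, and S.~Khanna.
Approximating longest directed paths and cycles.
In \emph{Proc. ICALP}, pages 222--233, 2004.

\bibitem{CS23}
J.~Cardinal and R.~Steiner.
Inapproximability of shortest paths on perfect matching polytopes.
In \emph{Proc. IPCO}, 2023. arXiv:2210.14608.

\bibitem{CGYZ06}
G.~Chen, Z.~Gao, X.~Yu, and W.~Zang.
Approximating longest cycles in graphs with bounded degrees.
\emph{SIAM J. Comput.}, 36(3):635--656, 2006.

\bibitem{ET76}
S.~Even and R.~E. Tarjan.
Computing an $st$-numbering.
\emph{Theoret. Comput. Sci.}, 2(3):339--344, 1976.

\bibitem{FM10}
T.~Feder and R.~Motwani.
Finding large cycles in Hamiltonian graphs.
\emph{Discrete Appl. Math.}, 158(8):882--893, 2010. Preliminary version in SODA 2005.

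\bibitem{FMS02}
T.~Feder, R.~Motwani, and C.~Subi.
Approximating the longest cycle problem in sparse graphs.
\emph{SIAM J. Comput.}, 31(5):1596--1607, 2002.

\bibitem{FNR15}
T.~Fukunaga, Z.~Nutov, and R.~Ravi.
Iterative rounding approximation algorithms for degree-bounded node-connectivity network design.
\emph{SIAM J. Comput.}, 44(5):1202--1229, 2015.

\bibitem{FR94}
M.~F\"urer and B.~Raghavachari.
Approximating the minimum-degree Steiner tree to within one of optimal.
\emph{J. Algorithms}, 17(3):409--423, 1994.

\bibitem{G07}
H.~N. Gabow.
Finding paths and cycles of superpolylogarithmic length.
\emph{SIAM J. Comput.}, 36(6):1648--1671, 2007.

\bibitem{GN08}
H.~N. Gabow and S.~Nie.
Finding long paths, cycles and circuits.
In \emph{Proc. ISAAC}, pages 752--763, 2008.

\bibitem{HT73}
J.~E. Hopcroft and R.~E. Tarjan.
Dividing a graph into triconnected components.
\emph{SIAM J. Comput.}, 2(3):135--158, 1973.

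\bibitem{JW93}
B.~Jackson and N.~C. Wormald.
Longest cycles in 3-connected graphs of bounded maximum degree.
In \emph{Graphs, Matrices, and Designs}, pages 237--254. Dekker, 1993.

\bibitem{J01}
K.~Jain.
A factor 2 approximation algorithm for the generalized Steiner network problem.
\emph{Combinatorica}, 21(1):39--60, 2001.

\bibitem{KMR97}
D.~Karger, R.~Motwani, and G.~D.~S. Ramkumar.
On approximating the longest path in a graph.
\emph{Algorithmica}, 18(1):82--98, 1997.

\bibitem{LNSS09}
L.~C. Lau, J.~Naor, M.~R. Salavatipour, and M.~Singh.
Survivable network design with degree or order constraints.
\emph{SIAM J. Comput.}, 39(3):1062--1087, 2009.

\bibitem{SL15}
M.~Singh and L.~C. Lau.
Approximating minimum bounded degree spanning trees to within one of optimal.
\emph{J. ACM}, 62(1), 2015.

\bibitem{T66}
W.~T. Tutte.
\emph{Connectivity in Graphs}.
University of Toronto Press, 1966.

\bibitem{V04}
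S.~Vishwanathan.
An approximation algorithm for finding long paths in Hamiltonian graphs.
\emph{J. Algorithms}, 50(2):246--256, 2004.

\bibitem{WM67}
M.~E. Watkins and D.~M. Mesner.
Cycles and connectivity in graphs.
\emph{Canad. J. Math.}, 19:1319--1328, 1967.

\end{thebibliography}

\end{document}
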